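\documentclass[10pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{assumption}{A\hspace{-3pt}}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\sfa}{\mathsf a}
\newcommand{\sfd}{\mathsf d}
\newcommand{\hA}{\widehat A}
\newcommand{\eps}{\varepsilon}
\newcommand{\De}{\,\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\dv}{div}

\title{The generic turnpike phenomenon for McKean--Vlasov control:\\ large interactions, periodic turnpikes and Ma\~n\'e's conjecture}
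\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the long time behavior of McKean--Vlasov control problems on the torus, with quadratic control cost and analytic drift, when the interaction is neither small nor convex. For an open and dense set of interactions in the $C^2$ topology there is exactly one optimal long-run regime. It is a steady state or a periodic orbit, and it is a turnpike for every initial distribution and every terminal cost. The turnpike estimate is exponential for a steady state, and exponential up to a term $1/T$ for a periodic orbit. Only steady states occur when the drift is a gradient, whereas periodic turnpikes can occur on open sets otherwise. The proof rests on a dichotomy for the decay of the least action of closed trajectories. It uses neither a closing lemma nor any hyperbolicity of the unperturbed problem. The same proof applies to Tonelli Lagrangians, and gives Ma\~n\'e's conjecture in the $C^2$ topology on closed manifolds of any dimension.
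\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the optimal trajectories, over a long horizon $T$, of the McKean--Vlasov control problem
\begin{equation}\label{eq:control}
U_T(m_0)=\inf_\alpha\int_0^T\Big(\tfrac12\mathbb E|\alpha_t|^2+F(m_t)\Big)\De t+G(m_T),\qquad \De X_t=(b(X_t)+\alpha_t)\De t+\sqrt2\De B_t ,
\end{equation}
where $X_t\in\T^d$ and $m_t$ is the law of $X_t$. Optimal controls have the form $-\nabla u_t(X_t)$, where $(m,u)$ solves the potential mean field game system
\begin{equation}\label{eq:mfg}
\begin{cases}
\partial_tu+\Delta u+b\cdot\nabla u-\frac12|\nabla u|^2+\delta F(m_t)=0,\\
\partial_tm-\Delta m+\dv\big((b-\nabla u)m\big)=0,
\end{cases}
\end{equation}
with $u_T=\delta G(m_T)$. Here $\delta F$ is the linear derivative of $F$.

Cecchin, Conforti, Durmus and Eichinger \cite{CCDE} studied such systems on $\R^d$ with a confining drift. They proved that, if the interaction is small, solutions stay exponentially close to a stationary solution away from the two ends of the time interval. This is the exponential turnpike property. As they point out, it cannot hold for all interactions: Masoero \cite{Mas} found examples in which no steady state is optimal in the long run.

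We ask what replaces the turnpike when the interaction is large. System \eqref{eq:mfg} is an infinite-dimensional Hamiltonian system, so the optimal long-run motion could a priori be quasi-periodic or chaotic. We prove that for a generic interaction it is stationary or periodic, and that it attracts all optimal trajectories.

\paragraph{Literature review.}
Global turnpike theorems for \eqref{eq:mfg} are known under Lasry--Lions monotonicity \cite{CLLP,CP,CMY}, under mild violations of it \cite{CiP}, under displacement monotonicity \cite{CMe}, and under smallness \cite{CCDE}. Without such conditions, Cardaliaguet and Masoero \cite{CM,Mas} developed a weak KAM theory for \eqref{eq:control}. It identifies the asymptotics of the value but not the shape of the optimal regime. Cirant and De Bernardi \cite{CDB} proved a local turnpike theorem near nondegenerate stationary solutions, and raised the question of global behavior. H\"ofer \cite{Ho} showed that limit points of equilibria are stationary in a class of discounted potential games. Periodic turnpikes in control theory are surveyed in \cite{TZ}.

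The finite-dimensional form of our question goes back to Ma\~n\'e \cite{Ma}. His conjecture predicts that, after a generic potential is added to a Tonelli Lagrangian, the Aubry set is a single fixed point or periodic orbit. Figalli and Rifford \cite{FR} obtained density in the $C^1$ topology, and in the $C^2$ topology under additional smoothness assumptions on critical subsolutions. On surfaces, the $C^2$ conjecture was proved by Contreras \cite{C24}, using the generic hyperbolicity theorem of Contreras, Figalli and Rifford \cite{CFR}. We know of no proof in higher dimension. The analogous statement for Lipschitz observables over expanding maps is Contreras' theorem \cite{C16}; see also \cite{HLMXZ}.

\paragraph{Informal statement of the main results.}
Precise statements are given in Section \ref{sec:main}.

\begin{theorem}[Informal statement]
Let $b$ be analytic. For $F$ in an open and dense set of $C^2$ interactions, \eqref{eq:mfg} has a stationary or time-periodic solution $Z^\infty$ such that every optimal solution $Z=(m,u)$ of \eqref{eq:control} satisfies
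\[
\operatorname{dist}\big(Z_t,\text{orbit of }Z^\infty\big)\le C\big(e^{-\omega t}+e^{-\omega(T-t)}+1/T\big),\qquad t\in[1,T-1].
\]
The term $1/T$ is absent if $Z^\infty$ is stationary, which is always the case when $b$ is a gradient. Moreover, Ma\~n\'e's conjecture holds in the $C^2$ topology in every dimension.
\end{theorem}

Here is the idea of the proof. Normalize the optimal mean cost to zero, and let $\sfa(T)$ be the least total action of a loop of period at most $T$, very short loops being excluded. Let $\Gamma$ be a minimizing loop, with period $p$ and action $a$, and let $\gamma$ be the distance between its closest strands. A penalty of size $\eps$ in $C^2$ which vanishes on $\Gamma$ can charge about $\eps\gamma^2$ for leaving $\Gamma$. This makes $\Gamma$ essentially optimal if $a\ll\eps\gamma^2$. Cutting $\Gamma$ at a near self-intersection shows that $\gamma^2$ is at least of order $\sfa(p/2)$. There are then two cases.
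\begin{itemize}
\item If $\sfa$ decays fast, then $\sfa(p/2)\gg\sfa(p)$ for suitable $p$, and the condition $a\ll\eps\gamma^2$ holds.
\item If $\sfa$ decays slowly, we choose $p$ so that slightly longer loops are not appreciably cheaper. The penalty then only has to break a tie. We show that an optimal trajectory which leaves $\Gamma$ contains a loop, barely longer than $p$, which pays the penalty. The mean cost of this loop exceeds that of $\Gamma$, which contradicts optimality.
\end{itemize}
The second case is the main new argument. The dichotomy also tolerates the loss of any power of $\log(1/\gamma)$. This is what makes the mean field problem accessible: there the penalty must be smooth in a weak norm, while the cost of modifying a trajectory is measured in a strong one.

Several ingredients come from earlier work. Penalizing the distance to a periodic orbit, comparing its action with its gap, and cutting it at near self-intersections are ideas from ergodic optimization \cite{YH,QS,C16,HLMXZ}. Lemma \ref{lem:cross} is a quantitative form of Mather's graph property \cite{Mat}. That a transversally convex potential creates hyperbolicity goes back to Contreras and Iturriaga \cite{CI}. We also use the analytic smoothing estimate of Foias and Temam \cite{FT} and a compactness argument in the style of Simon \cite{Si}.

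\paragraph{Organization.}
Section \ref{sec:main} contains the assumptions and the results. Section \ref{sec:extremals} collects estimates on solutions of \eqref{eq:mfg}. In Section \ref{sec:confine} we select the loop and confine the optimal motion to a tube around it. In Section \ref{sec:turnpike} we study the motion inside the tube and prove the turnpike estimates. Section \ref{sec:tonelli} treats Tonelli Lagrangians.

\paragraph{Notation and convention.}
$\cP$ is the set of probability measures on $\T^d=\R^d/\mathbb Z^d$, with the weak topology. Measures are identified with their densities, $\ip fm=\int f\De m$, and a dot denotes a time derivative. The norm $\|\cdot\|$ is that of $C^2(\T^d)$, and $\|(m,u)\|=\|m\|+\|u\|$. We fix an integer $k\ge d+4$ and set $\cH=H^{-(k+d)}(\T^d)$. Its scalar product is $(\rho,\rho')_\cH=\ip{J\rho}{\rho'}$, where $J$ is the Fourier multiplier $(1+|\xi|^2)^{-(k+d)}$. Constants $C$ may change from line to line.

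\section{Main results}\label{sec:main}

\begin{assumption}[Drift]\label{ass:b}
The vector field $b:\T^d\to\R^d$ is real analytic.
\end{assumption}

Let $\cC$ be the space of functions $F:\cP\to\R$ having linear derivatives $\delta F(m)\in C^k(\T^d)$ and $\delta^2F(m)\in C^k(\T^d\times\T^d)$ which depend continuously on $m$. Thus
\[
F(m')-F(m)=\int_0^1\ip{\delta F(m+r(m'-m))}{m'-m}\De r,
\]
and $\delta^2F$ is related to $\delta F$ in the same way. We normalize the derivatives to have zero Lebesgue mean in each variable, and set
\[
\|F\|_\cC=\sup_{m\in\cP}\big(|F(m)|+\|\delta F(m)\|_{C^k}+\|\delta^2F(m)\|_{C^k}\big).
\]
The Dirac mass at $x$ is a $C^k$ function of $x$ with values in $\cH$. Hence a $C^2$ function on $\cH$ restricts to an element of $\cC$, whose norm is controlled by the $C^2$ norm.

\begin{assumption}[Interactions]\label{ass:F}
The costs $F$ and $G$ belong to $\cC$.
\end{assumption}

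\begin{definition}
A \emph{path} on a compact interval $I$ is a pair $x=(m,\alpha)$, with $m\in C(I;\cP)$ and $\alpha\in L^2(m_t\De t)$, such that $\dot m=\Delta m-\dv((b+\alpha)m)$ in the sense of distributions. Its \emph{action} is
\[
A_F(x)=A_F(x;I)=\int_I\Big(\frac12\int|\alpha_t|^2\De m_t+F(m_t)\Big)\De t .
\]
A \emph{loop} of period $|I|$ is a path for which $m$ takes the same value at both ends. A \emph{steady state} is a path that does not depend on time. The \emph{ergodic value} $\lambda(F)$ is the infimum of $A_F(x)/|I|$ over all loops, and a loop is \emph{optimal} if it attains this infimum. We set $\hA_F(x)=A_F(x)-\lambda(F)|I|$.
\end{definition}

Thus $\hA_F\ge0$ on loops, and $|\lambda(F)-\lambda(F')|\le\sup|F-F'|$. We understand \eqref{eq:control} as the minimization of $A_F(x)+G(m_T)$ over paths on $[0,T]$ starting from $m_0$.

\begin{definition}
An \emph{extremal} of $F$ is a classical solution $Z=(m,u)$ of \eqref{eq:mfg} on an open interval. We subtract from $u_t$ its spatial mean, and we identify $Z$ with the path $(m,-\nabla u)$. An extremal is \emph{complete} if it is defined on $\R$. It is \emph{semi-static} if its restriction to each compact interval minimizes $\hA_F$ among paths, of any duration, with the same endpoints. We write $\cN(F)$ for the set of complete semi-static extremals.
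\end{definition}

The set $\cN(F)$ is the analogue of the Ma\~n\'e set. It contains every limit of optimal solutions of \eqref{eq:control} observed far from both ends of $[0,T]$ (Lemma \ref{lem:static}).

\begin{theorem}\label{thm:main}
Assume \textbf{A}\ref{ass:b}. There is an open and dense set $\cO\subset\cC$ such that the following holds for every $F\in\cO$.
\begin{enumerate}[(a)]
\item $\cN(F)$ consists of the time translates of a single extremal $Z^\infty$, which is stationary or periodic. Up to translation and repetition, $Z^\infty$ is the only optimal loop.
\item There is $\omega>0$, and for each $G\in\cC$ there is $C<\infty$, with the following property. Let $T\ge2$, let $m_0\in\cP$, and let $Z$ be any optimal solution of \eqref{eq:control}. Then, for all $t\in[1,T-1]$,
\begin{align}
\|Z_t-Z^\infty\|&\le C\big(e^{-\omega t}+e^{-\omega(T-t)}\big)&&\text{if $Z^\infty$ is stationary,}\label{eq:tpS}\\
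\min_{r\in\R}\|Z_t-Z^\infty_r\|&\le C\big(e^{-\omega t}+e^{-\omega(T-t)}+1/T\big)&&\text{otherwise.}\label{eq:tpP}
\end{align}
\end{enumerate}
\end{theorem}

These estimates control the density, the feedback and the Hessian of $u$. The term $1/T$ arises because an optimal trajectory may run slightly faster or slower than $Z^\infty$ in order to finish at a favorable phase. The next statement shows that both alternatives are needed.

\begin{prop}\label{prop:alternatives}
\begin{enumerate}[(i)]
\item If $b$ is the gradient of a function on $\T^d$, then $Z^\infty$ is stationary for every $F\in\cO$.
\item Let $d=1$, $b\equiv1$ and $F_\kappa(m)=-\kappa\iint\cos(2\pi(x-y))\De m(x)\De m(y)$. If $\kappa$ is large, then $Z^\infty$ is periodic and not stationary for every $F\in\cO$ close to $F_\kappa$.
\end{enumerate}
\end{prop}

Now let $M$ be a closed connected manifold. Let $L:TM\to\R$ be a smooth Tonelli Lagrangian, that is, $L$ is superlinear in the velocity and $\partial_{vv}L$ is positive definite. Its Ma\~n\'e set is the union of its complete semi-static orbits, and contains the Aubry and Mather sets \cite{CIbook}.

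\begin{theorem}\label{thm:mane}
For $F$ in an open and dense subset of $C^2(M)$, the Ma\~n\'e set of $L+F$ is a single hyperbolic fixed point, or a single periodic orbit which is hyperbolic in its energy level. In particular it coincides with the Aubry set and the Mather set.
\end{theorem}

\begin{remark}
We record what is not proved. Unlike \cite{CCDE}, we work on the torus, with constant noise and quadratic control cost, and our constants are not explicit. Theorem \ref{thm:main} concerns the optimal solutions of \eqref{eq:mfg}; non-monotone systems can have many other solutions \cite{Ci}. Genericity refers to the whole space $\cC$, and not to a subclass such as pair potentials. Finally, Ma\~n\'e asked his question in the $C^\infty$ topology, and our argument does not reach $C^{2+\beta}$ for any $\beta>0$.
\end{remark}

\section{Estimates on extremals}\label{sec:extremals}

We assume \textbf{A}\ref{ass:b} and \textbf{A}\ref{ass:F}. In this section constants are uniform for $F$ and $G$ in bounded subsets of $\cC$.

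Suppose that $u$ solves the first equation of \eqref{eq:mfg} with a source $f_t$ in place of $\delta F(m_t)$. Differentiating $\ip{u_r}{m'_r}$ shows that every path $(m',\alpha')$ on $[s,t]$ satisfies
\begin{equation}\label{eq:verif}
\int_s^t\Big(\frac12\int|\alpha'|^2\De m'+\ip f{m'}\Big)\De r=\ip{u_s}{m'_s}-\ip{u_t}{m'_t}+\frac12\int_s^t\!\!\int|\alpha'+\nabla u|^2\De m'\De r .
\end{equation}
Hence, if $Z=(m,u)$ is an extremal and $x'=(m+\rho,-\nabla u+\beta)$ is a path on $[s,t]$, then
\begin{equation}\label{eq:expand}
\begin{split}
A_F(x')-A_F(Z;[s,t])={}&\ip{u_s}{\rho_s}-\ip{u_t}{\rho_t}\\
&+\int_s^t\Big(\frac12\int|\beta|^2\De(m+\rho)+F(m+\rho)-F(m)-\ip{\delta F(m)}\rho\Big)\De r .
\end{split}
\end{equation}
The \emph{energy} of an extremal is
\begin{equation}\label{eq:energy}
E=\frac12\int|\nabla u|^2\De m+F(m)+\ip u{\dot m}=F(m)+\ip{\Delta u+b\cdot\nabla u-\tfrac12|\nabla u|^2}m .
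\end{equation}
The derivative of the last expression in a direction $(\rho,v)$ is $\ip v{\dot m}-\ip{\dot u}\rho$. In particular $E$ is constant in time.

\begin{lemma}\label{lem:reg}
\begin{enumerate}[(i)]
\item Problem \eqref{eq:control} has minimizers, and they are extremals on $(0,T)$. For each $p>0$ the action has minimizers among loops of period $p$, and they extend to complete periodic extremals.
\item If $Z$ is an extremal on $(t-1,t+1)$, then
\[
m_t\ge1/C,\qquad \|m_t\|_{C^{k+1}}+\|u_t\|_{C^{k+1}}+\|\dot Z_t\|+\|\ddot Z_t\|\le C .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_t=\delta F(m_t)$. Before the mean of $u$ is subtracted, \eqref{eq:mfg} is equivalent to the following equations for $\psi=e^{-u/2}$ and $\tilde\psi=m/\psi$:
\begin{equation}\label{eq:HC}
-\partial_t\psi=\Delta\psi+b\cdot\nabla\psi-\tfrac12f\psi,\qquad \partial_t\tilde\psi=\Delta\tilde\psi-\dv(b\tilde\psi)-\tfrac12f\tilde\psi .
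\end{equation}

(i) In the variables $(m,\alpha m)$ the constraint is linear, and the control cost is convex and lower semicontinuous. Minimizers therefore exist by the direct method, as in \cite{BC}. Comparing a minimizer with its convex combinations with other paths shows that it also minimizes the linear problem in which $F$ and $G$ are replaced by $\ip{f_t}\cdot$ and $\ip{\delta G(m_T)}\cdot$.

For \eqref{eq:control}, solve the first equation of \eqref{eq:HC} with $\psi_T=e^{-\delta G(m_T)/2}$. For loops, the Krein--Rutman theorem gives a positive solution with $\psi_{t+p}=c\psi_t$, and the Fokker--Planck equation with the periodic drift $b-\nabla u$ has a periodic solution. In both cases \eqref{eq:verif} forces $\alpha=-\nabla u$.

(ii) Normalize $\sup\psi_t=1$, and recall that $\int\psi\tilde\psi=1$. By Harnack's inequality and the maximum principle, $\psi$ and $\tilde\psi$ lie between $1/C$ and $C$ on $[t-\frac34,t+\frac34]$. Interior parabolic estimates \cite{Li} then bound them in $C^{k+1}$ on $[t-\frac12,t+\frac12]$. The time derivatives are read off the equations.
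\end{proof}

We shall often use two consequences. First, if $F_i\to F$ in $\cC$, any sequence of extremals of $F_i$ on intervals exhausting $\R$ has a subsequence converging to a complete extremal of $F$. The convergence holds for $Z$ and $\dot Z$ in the norm $\|\cdot\|$, locally uniformly in time. Second, two densities which are bounded in $\|\cdot\|$ and bounded away from zero are joined in unit time, with bounded action, by linear interpolation.

\begin{lemma}[Moving an endpoint, changing the duration]\label{lem:move}
Fix $\tau\in(0,1]$. There are $c_0,C>0$ such that the following holds for every extremal $Z$ on $(s-1,t+1)$, where $A=A_F(Z;[s,t])$.
\begin{enumerate}[(i)]
\item Let $t-s\ge\tau$, and let $\zeta$ have zero mean and $\|\zeta\|\le c_0$. On $[s,t]$ there are
\begin{itemize}
\item a path from $m_s+\zeta$ to $m_t$ with action at most $A+\ip{u_s}\zeta+C\|\zeta\|^2$;
\item a path from $m_s$ to $m_t+\zeta$ with action at most $A-\ip{u_t}\zeta+C\|\zeta\|^2$.
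\end{itemize}
Their densities differ from $m$ only during a time $\tau$, and by at most $\|\zeta\|$.
\item Let $t-s\ge1$ and $|h|\le c_0(t-s)$, and suppose that $Z$ extends to $(s-1,t+2)$. There is a path of duration $t-s+h$ from $m_s$ to $m_t$ with action at most $A+Eh+Ch^2/(t-s)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $\rho_r=(1-(r-s)/\tau)_+\zeta$, or $\rho_r=(1-(t-r)/\tau)_+\zeta$ for the second path. Define $\beta$ by
\[
(m+\rho)\beta=\nabla\Delta^{-1}\big(-\dot\rho+\Delta\rho-\dv((b-\nabla u)\rho)\big).
\]
Then $(m+\rho,-\nabla u+\beta)$ is a path and $\|\beta_r\|_{L^2}\le C\|\zeta\|$. Apply \eqref{eq:expand}.

(ii) Divide $[s,t]$ into $n=\lfloor t-s\rfloor$ equal intervals, and let $\sigma=h/n$. For each such interval $[r,r']$, follow $Z$ on $[r,r'+\sigma]$ and use (i) to move the endpoint to $m_{r'}$. By \eqref{eq:energy}, the action exceeds $A_F(Z;[r,r'])$ by at most
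\[
\int_{r'}^{r'+\sigma}\big(E-\ip u{\dot m}\big)+\ip{u_{r'+\sigma}}{m_{r'+\sigma}-m_{r'}}+C\sigma^2\le E\sigma+C\sigma^2 .
\]
Concatenate the $n$ paths.
\end{proof}

\begin{lemma}[Semi-static extremals]\label{lem:static}
\begin{enumerate}[(i)]
\item If $Z\in\cN(F)$, then $E=\lambda(F)$ and $|\hA_F(Z;I)|\le C$ for every compact interval $I$.
\item Let $Z\in\cN(F)$, $t-s\ge\tau$ and $\zeta=m_t-m_s$, with $\|\zeta\|\le c_0$. Then
\begin{equation}\label{eq:return}
\hA_F(Z;[s,t])+\ip{u_s}\zeta\le C\|\zeta\|^2 .
\end{equation}
Consequently, moving the initial point of $Z|_{[s,t]}$ by $\zeta$ gives a loop with $\hA_F\le C\|\zeta\|^2$.
\item Let $F_i\to F$, and let extremals $Z^i$ of $F_i$ converge to a complete extremal $Z$. Suppose that, for each compact interval $I$, replacing $Z^i|_I$ by a path of bounded duration with the same endpoints lowers $\hA_{F_i}$ by at most $o(1)$. Then $Z\in\cN(F)$. This applies in particular if $Z^i\in\cN(F_i)$.
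\item For large $T$, optimal solutions of \eqref{eq:control} satisfy $|E-\lambda(F)|\le C/\sqrt T$. Let $Z^i$ be optimal on $[0,T_i]$, with arbitrary initial laws, and let $t_i\to\infty$ and $T_i-t_i\to\infty$. Then every limit of $Z^i_{t_i+\cdot}$ belongs to $\cN(F)$.
\end{enumerate}
In particular $\cN(F)$ is nonempty and compact.
\end{lemma}

\begin{proof}
(i) Apply Lemma \ref{lem:move}(ii) with small $h$ of both signs to get $E=\lambda(F)$. For the upper bound on $\hA_F$, compare $Z$ with the linear interpolation between its endpoints. For the lower bound, close $Z$ into a loop by linear interpolation.

(ii) Move the endpoint of $Z|_{[s-1,s]}$ to $m_t$, and compare the resulting path with $Z|_{[s-1,t]}$.

(iii) Suppose that some path from $m_s$ to $m_t$ is strictly better than $Z|_{[s,t]}$. By Lemma \ref{lem:move}(i), used on $[s-1,s]$ and $[t,t+1]$, it can be inserted in $Z^i$ at an extra cost $o(1)$. This contradicts the assumption.

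(iv) We first check that $|U_T(m_0)-\lambda(F)T|\le C$. For the lower bound, close the restriction of an optimal solution to $[1,T-1]$. For the upper bound, take a loop which is minimizing for its period and has mean action at most $\lambda(F)+1/T$. By averaging, its periodic extension has a piece of duration $T-2$ with $\hA_F\le1$. The start of this piece can be reached from $m_0$ by using the zero control for a unit time and then interpolating linearly.

Lemma \ref{lem:move}(ii) with $h=\pm\sqrt T$ now gives $-C\le\pm(E-\lambda(F))\sqrt T+C$. This is the first claim. It shows that a bounded change of duration can be compensated, on an interval of length at least $T/3$, at a cost $o(1)$ in $\hA_F$. By optimality, the assumption of (iii) holds for $Z^i_{t_i+\cdot}$.
\end{proof}

We call $F$ a \emph{polynomial} if it is a polynomial in finitely many Fourier coefficients of $m$. Polynomials are dense in $\cC$. Indeed, let $K_n$ be the Fej\'er kernel. The functions $m\mapsto F((1-\frac1n)K_n*m+\frac1n)$ converge to $F$ in $\cC$, because $\cP$ is compact. Each of them is a $C^2$ function of finitely many Fourier coefficients, on a neighborhood of the compact range of these coefficients. It can therefore be approximated in $C^2$ by polynomials.

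\section{Confinement near a loop}\label{sec:confine}

Throughout this section $F$ is a polynomial, $\lambda(F)=0$, and \emph{no steady state is optimal}.

Suppose that $Z\in\cN(F)$ and $\dot m_t=0$. Since $E=0$, formula \eqref{eq:energy} shows that $(m_t,-\nabla u_t)$ is a steady state of zero cost, which is excluded. By compactness there is $c_1>0$ such that $\|\dot m_t\|_\cH\ge2c_1$ on $\cN(F)$. We fix $\tau\in(0,1]$ so that
\begin{equation}\label{eq:tau}
8\tau\|\ddot m_t\|_\cH\le c_1
\end{equation}
for all complete extremals of all $F'$ with $\|F'-F\|_\cC\le1$.

\subsection{Comparison of weak and strong norms}

\begin{lemma}\label{lem:analytic}
There are $\eps_0,j_0,C>0$ with the following property. Let $\|V\|_\cC\le1$, and suppose that $\delta V(m)=c(m)J(m-\nu(m))$, where $|c(m)|\le\eps_0$ and $\nu(m)$ lies on a complete extremal of $F$. Let $(m,u)$ and $(m',u')$ be complete extremals, each of either $F$ or $F+V$. Then $g=m_t-m'_{t'}$ and $g=u_t-u'_{t'}$ satisfy
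\begin{equation}\label{eq:interp}
\|g\|\le C\big(\log\tfrac1\gamma\big)^{j_0}\|g\|_\cH+C\gamma^2\qquad\text{for all }\gamma\in(0,\tfrac13).
\end{equation}
\end{lemma}

\begin{proof}
For $R\in[0,\infty]$ let $\varpi(\xi)=e^{r_0\min(|\xi|,R)}$ and $[g]_R=\sum_\xi\varpi(\xi)|\hat g(\xi)|$. This norm is submultiplicative. We choose $r_0>0$ so that $[b]_\infty$ and $[\dv b]_\infty$ are finite.

Let $R<\infty$ and $\dot g=\Delta g+B\cdot\nabla g+qg$ on $[0,\frac12]$, with $[B]_R,[q]_R\le N$. Then
\[
\frac{\mathrm d}{\mathrm dt}\sum_\xi\varpi^{2t}|\hat g|\le\sum_\xi\big(2r_0|\xi|-4\pi^2|\xi|^2+N(2\pi|\xi|+1)\big)\varpi^{2t}|\hat g|\le C_N\sum_\xi\varpi^{2t}|\hat g| .
\]
Hence $[g_{1/2}]_R\le e^{C_N}[g_0]_0$, uniformly in $R$.

Apply this to \eqref{eq:HC}, using the $C^{k+1}$ bounds from the proof of Lemma \ref{lem:reg}. We obtain $N_0$, independent of $R$, such that $[m_t]_0\le N_0^2$ and
\[
\sup_t[\delta V(m_t)]_R\le1\quad\Longrightarrow\quad[\psi_t]_R,\ [\tilde\psi_t]_R\le N_0\ \text{ and }\ [m_t]_R\le N_0^2\quad\text{for all }t .
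\]
Here $\psi$ is normalized by $\sup\psi_t=1$. The case $V=0$ gives $[\nu(m)]_R\le N_0^2$.

Take $\eps_0=1/(3N_0^2)$. The function $R\mapsto\sup_t[m_t]_R$ is finite and continuous. It is at most $N_0^2$ at $R=0$, and also whenever it is at most $2N_0^2$. So it is at most $N_0^2$ for every $R$.

Thus $m_t$ and $\psi_t$ extend to bounded holomorphic functions on a fixed strip. Since $\psi_t\ge1/C$ on $\T^d$, so does $u_t$, on a thinner strip. To obtain \eqref{eq:interp}, split the Fourier series of $g$ at $|\xi|=C\log(1/\gamma)$.
\end{proof}

\subsection{Selection of the loop}

\begin{prop}\label{prop:select}
There is a sequence of periodic extremals $\Gamma=(\mu,w)$ of $F$, with periods $p\ge\tau$ and actions $a$ per period, and a sequence of numbers $\gamma\to0$, with the following properties. Here $\Lambda=\log(1/\gamma)$, and the index of the sequence is omitted.
\begin{enumerate}[(i)]
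\item $a\le\Lambda^{2j_0+1}\gamma^2$.
\item $\|\mu_t-\mu_{t'}\|_\cH\ge8\gamma$ whenever $t$ and $t'$ are at distance at least $\tau$ in $\R/p\mathbb Z$.
\item For each $n$, far enough along the sequence, we have $a/p\le\Lambda^{-n}\gamma^2$, and every loop $x$ of period $S\in[\tau,(1+\gamma^{1/3})p+\Lambda^n]$ satisfies
\begin{equation}\label{eq:plateau}
A_F(x)\ge\frac ap\,S-\Lambda^{-n}\gamma^2 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
For $T\ge\tau$ let $\sfa(T)\ge0$ be the least action of a loop with period in $[\tau,T]$. By Lemma \ref{lem:reg}, the minimum is attained and $\sfa$ is lower semicontinuous. The function $\sfa$ is nonincreasing. It tends to $0$ by Lemma \ref{lem:static}(ii), because an element of $\cN(F)$ has precompact range.

Suppose first that $\sfa$ vanishes somewhere. Let $p$ be its first zero, and let $\Gamma$ be a loop of period $p$ and zero action. An equality $\mu_t=\mu_{t'}$, with $t,t'$ as in (ii), would split $\Gamma$ into two shorter loops of zero action. So the constant sequence $\Gamma$ satisfies (i)--(iii) with any sequence of small enough $\gamma\to0$. From now on $\sfa>0$.

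\smallskip
\noindent\underline{Step 1: the gap.}
Consider any sequence of loops $\Gamma$ with periods $p$ and actions $a=\sfa(p)\to0$. Then $p\to\infty$. Take $t<t'<t+p$ as in (ii), and let $\zeta=\mu_{t'}-\mu_t$.

If $\|\zeta\|\le c_0$, move by $\zeta$ the initial point of $\Gamma|_{[t,t']}$ and the final point of $\Gamma|_{[t',t+p]}$. This gives two loops. The linear terms in Lemma \ref{lem:move}(i) cancel, so their total action is at most $a+C\|\zeta\|^2$. The shorter loop has action at least $\sfa(p/2)$, and the longer one has action at least $a$. Hence $\sfa(p/2)\le C\|\zeta\|^2$. This inequality is trivial if $\|\zeta\|>c_0$.

Define the small number $\gamma$ by
\[
\gamma^2\Lambda^{2j_0+1}=\sfa(p/2).
\]
Then (i) holds. By \eqref{eq:interp} we have $\|\zeta\|_\cH^2\ge\gamma^2\Lambda/C$, which gives (ii) after finitely many terms are discarded. It remains to choose the loops so that (iii) holds.

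\smallskip
\noindent\underline{Step 2: fast decay.}
Suppose that, for some $\sigma>0$, we have $\sfa(T)<\exp(-T^\sigma)$ for arbitrarily large $T$. Put $g_i=\log(1/\sfa(2^i))$. Then $\limsup_i2^{-\sigma i}g_i>0$, so $g_i\ge2^{\sigma/2}g_{i-1}$ for infinitely many $i$.

For such $i$ let $\Gamma$ attain $\sfa(2^i)$. Since $\sfa(p/2)\ge\sfa(2^{i-1})$, we get $a\le\sfa(p/2)^{2^{\sigma/2}}\le\gamma^{2+c}$ for some $c>0$. For $S$ as in (iii) it follows that $aS/p\le a(2+\Lambda^n/\tau)\le\Lambda^{-n}\gamma^2$, and likewise $a/p\le\Lambda^{-n}\gamma^2$. So \eqref{eq:plateau} follows from $A_F(x)\ge0$.

\smallskip
\noindent\underline{Step 3: slow decay.}
Otherwise, for every $\sigma>0$ we have $\sfa(T)\ge\exp(-T^\sigma)$ for all large $T$. For $\eta>0$ the function $\sfa(T)e^{\eta T}$ then attains its minimum at some $p$. A loop $\Gamma$ attaining $a=\sfa(p)$ has period exactly $p$.

Let $\eta\to0$. Since $ae^{\eta p}\le\sfa(T)e^{\eta T}$ for each $T$, we have $a\to0$ and, eventually, $\eta p\le2\log(1/a)$. Moreover, for every $\sigma>0$ we eventually have
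\[
p^\sigma\ge\log(1/a)\ge\log(1/\sfa(p/2))\ge\Lambda .
\]
So $p$ eventually exceeds any given power of $\Lambda$. With (i), this proves the bound on $a/p$.

Let $h=\gamma^{1/3}p+\Lambda^n$. A loop $x$ with period $S\in[\tau,p+h]$ has $A_F(x)\ge ae^{-\eta h}\ge a(1-\eta h)$. Therefore
\[
\frac ap\,S-A_F(x)\le a\,\frac hp\,(1+\eta p)\le3a\log\frac1a\,\Big(\gamma^{1/3}+\frac{\Lambda^n}p\Big).
\]
By (i), $a\log(1/a)\le2\Lambda^{2j_0+2}\gamma^2$. The last factor is eventually smaller than any given power of $1/\Lambda$. This proves \eqref{eq:plateau}.
\end{proof}

For a density $m$, let $\cU(m)$ be the infimum of $A_F$ over paths of any duration from $m$ to the Lebesgue measure. Loops have nonnegative action, so linear interpolation shows that $\cU$ is bounded on sets of densities which are bounded in $\|\cdot\|$ and bounded away from zero. For a path through such densities we define the \emph{defect}
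\[
R(x;[s,t])=A_F(x;[s,t])+\cU(m_t)-\cU(m_s)\ge0 .
\]
It is additive in the interval, and the defect of $\Gamma$ over one period is $a$. Hence replacing $\Gamma|_I$ by another path with the same endpoints gains at most $a(1+|I|/\tau)$. By Lemma \ref{lem:static}(iii),
\begin{equation}\label{eq:limits}
\text{every limit of time translates of the loops $\Gamma$ belongs to $\cN(F)$.}
\end{equation}
In particular we may assume that $\|\dot\mu\|_\cH\ge c_1$.

\subsection{The penalty}

Let $\sfd(m)=\min_t\|m-\mu_t\|_\cH$. Since $F$ is a polynomial, differentiating \eqref{eq:mfg} shows that each time derivative of $\mu$ is bounded in $\cH$, uniformly along the sequence.

Suppose that $\sfd(m)<3\gamma$. By Proposition \ref{prop:select}(ii) and \eqref{eq:tau}, all $t\in\R/p\mathbb Z$ with $\|m-\mu_t\|_\cH<3\gamma$ lie in an interval of length $C\gamma$. On this interval $t\mapsto\|m-\mu_t\|^2_\cH$ is strictly convex. So $m$ has a unique nearest point $\mu_\varphi$. We call $\varphi=\varphi(m)\in\R/p\mathbb Z$ the \emph{phase} of $m$. It solves $(m-\mu_\varphi,\dot\mu_\varphi)_\cH=0$, so it is smooth, and the gradients in $\cH$ are
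\begin{equation}\label{eq:phase}
\nabla_\cH\varphi=\frac{\dot\mu_\varphi}{\|\dot\mu_\varphi\|_\cH^2-(m-\mu_\varphi,\ddot\mu_\varphi)_\cH},\qquad\nabla_\cH\frac{\sfd^2}2=m-\mu_\varphi .
\end{equation}

Fix a smooth nondecreasing function $\chi$ with $\chi(r)=r/2$ on $[0,1]$ and $\chi$ constant on $[4,\infty)$. For $\eps>0$ define
\begin{equation}\label{eq:V}
V(m)=\eps\gamma^2\chi\big(\sfd(m)^2/\gamma^2\big).
\end{equation}
By \eqref{eq:phase}, $\|V\|_\cC\le C\eps$ and $V$ is $C\eps\gamma$-Lipschitz on $\cH$, uniformly along the sequence. We fix $\eps$ small enough for Lemma \ref{lem:analytic} to apply. Since $V\ge0$ and $V$ vanishes on $\Gamma$,
\begin{equation}\label{eq:kappa}
0\le\lambda(F+V)\le a/p .
\end{equation}

In the rest of this section $Z=(m,u)$ is any element of $\cN(F+V)$. All statements hold far enough along the sequence, uniformly in $Z$. We write $X\lesssim Y$ if $X\le\Lambda^jY$ with an exponent $j$ that depends only on $j_0$. Fixed constants, including $1/\eps$, are absorbed in this notation. We put $\varphi_r=\varphi(m_r)$. The defect is always computed with $F$, not with $F+V$.

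\begin{lemma}\label{lem:cross}
If $\zeta$ has zero mean and $\|\zeta\|\le c_0$, then for every $\varphi$
\begin{equation}\label{eq:U}
|\cU(\mu_\varphi+\zeta)-\cU(\mu_\varphi)-\ip{w_\varphi}\zeta|\le a+C\|\zeta\|^2 .
\end{equation}
If $\sfd(m_r)\le\gamma$ and $I$ is either $[r,r+\tau]$ or $[r-\tau,r]$, then
\begin{equation}\label{eq:cross}
\|Z_r-\Gamma_{\varphi_r}\|^2\lesssim\gamma^2+R(Z;I).
\end{equation}
\end{lemma}

\begin{proof}
Move by $\zeta$ the initial point of $\Gamma|_{[\varphi,\varphi+\tau]}$, or the final point of $\Gamma|_{[\varphi-\tau,\varphi]}$. The new paths have nonnegative defect, and the old ones have defect at most $a$. This gives the two inequalities in \eqref{eq:U}.

Let $I=[r,r+\tau]$. Move the initial point of $Z|_I$, using Lemma \ref{lem:move}(i) for $F+V$. The integral of $V$ changes by at most $C\gamma\|\zeta\|$, so
\[
\cU(m_r+\zeta)-\cU(m_r)\le R(Z;I)+\ip{u_r}\zeta+C\|\zeta\|^2+C\gamma\|\zeta\| .
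\]
By \eqref{eq:interp}, $\|m_r-\mu_{\varphi_r}\|\lesssim\gamma$. Estimate both terms on the left by \eqref{eq:U}, and use $a\lesssim\gamma^2$. For $\|\zeta\|\le c_0/2$ we get
\[
\ip{w_{\varphi_r}-u_r}\zeta\lesssim\gamma^2+R(Z;I)+\|\zeta\|^2 .
\]
For $I=[r-\tau,r]$, moving the final point gives the same inequality with $-\zeta$ in place of $\zeta$.

If $\gamma^2+R(Z;I)>c_0^2/4$, then \eqref{eq:cross} is trivial. Otherwise, take the supremum over $\|\zeta\|^2=\gamma^2+R(Z;I)$. This bounds $w_{\varphi_r}-u_r$ in the dual of $C^2$, hence in $\cH$. We conclude with \eqref{eq:interp}.
\end{proof}

\subsection{Returns}

For $\theta\in(0,1)$, we call a time $r$ \emph{$\theta$-close} if
\[
\sfd(m_r)\le\theta\gamma\qquad\text{and}\qquad\|Z_r-\Gamma_{\varphi_r}\|\le\sqrt\gamma .
\]
The Fokker--Planck equation gives $\|\dot m_r-\dot\mu_{\varphi_r}\|_\cH\le C\|Z_r-\Gamma_{\varphi_r}\|$. By \eqref{eq:phase}, it follows that $|\dot\varphi_r-1|\le C\sqrt\gamma$ at $\theta$-close times.

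A \emph{$\theta$-return} is an interval $[s,t]$, with $s<t$, whose endpoints are $\theta$-close and have the same phase $\varphi$. Its length is at least $2\tau$. Indeed, $m_t-m_s$ is orthogonal to $\dot\mu_\varphi$, whereas $(\dot m_r,\dot\mu_\varphi)_\cH>0$ on $[s,s+2\tau]$ by \eqref{eq:tau}.

\begin{lemma}\label{lem:return}
There is an exponent $j_1$ such that the following holds for any fixed $n_1\ge n_2>3j_1$. Let $\theta_1=\Lambda^{-n_1}$ and $\theta=\Lambda^{-n_2}$, and let $(s,t)$ be an open interval which contains no $\theta_1$-return.
\begin{enumerate}[(i)]
\item The length $t-s$ is bounded by a constant, which may depend on $\Gamma$ and $\gamma$.
\item If $[s,t]$ is a $\theta$-return, then every time in $[s,t]$ is $\Lambda^{j_1}\theta^{1/3}$-close.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $S=t-s\ge2\tau$. Put $R=R(Z;[s,t])$ and $P=\int_s^tV(m_r)\De r$. We use Proposition \ref{prop:select}(iii) with $n$ large compared with $n_1$ and $j_0$.

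\smallskip
\noindent\underline{Step 1: the length.}
On the set of $\theta_1$-close times in $(s,t)$, the phase is injective and its derivative is at least $1-C\sqrt\gamma$. By the area formula, this set has measure at most $(1+\gamma^{1/3})p$.

For $r\in[s,t]$, let $I_r=[r,r+\tau]$ if $r+\tau\le t$, and $I_r=[r-\tau,r]$ otherwise. Then $I_r\subset[s,t]$ and $\int_s^tR(Z;I_r)\De r\le2\tau R$. Suppose that $r$ is not $\theta_1$-close. Then either $V(m_r)\ge\eps\theta_1^2\gamma^2/2$, or \eqref{eq:cross} forces $R(Z;I_r)\ge\gamma^2$. Hence
\begin{equation}\label{eq:length}
S\le(1+\gamma^{1/3})p+C\theta_1^{-2}\gamma^{-2}(R+P).
\end{equation}

By Lemma \ref{lem:static}(i) and \eqref{eq:kappa}, $R+P\le C+aS/p$. Since $a/p\le\Lambda^{-n}\gamma^2$, the term containing $S$ on the right of \eqref{eq:length} can be absorbed on the left. This proves (i).

\smallskip
\noindent\underline{Step 2: a return is barely longer than $\Gamma$.}
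Now let $[s,t]$ be a $\theta$-return, with phase $\varphi$ at both ends, and let $\zeta=m_t-m_s$. By \eqref{eq:interp}, the norms $\|m_s-\mu_\varphi\|$, $\|m_t-\mu_\varphi\|$ and $\|\zeta\|$ are $\lesssim\theta\gamma$. Inequality \eqref{eq:return} for $F+V$, together with \eqref{eq:kappa}, gives
\[
A_F(Z;[s,t])+P+\ip{u_s}\zeta\le\frac ap\,S+C\|\zeta\|^2 .
\]
By \eqref{eq:U}, $|\cU(m_t)-\cU(m_s)-\ip{w_\varphi}\zeta|\lesssim\gamma^2$. By \eqref{eq:cross}, $|\ip{w_\varphi-u_s}\zeta|\lesssim\gamma(\gamma^2+R)^{1/2}$. Adding these estimates and using Young's inequality, we obtain
\begin{equation}\label{eq:RP}
R+P\lesssim\gamma^2+\frac ap\,S .
\end{equation}

Insert this in \eqref{eq:length} and absorb as in Step 1. This gives $S\le4p+\Lambda^n$, and so $aS/p\le4a+\gamma^2\lesssim\gamma^2$. Returning to \eqref{eq:RP} and \eqref{eq:length}, we find
\begin{equation}\label{eq:short}
R+P\lesssim\gamma^2,\qquad S\le(1+\gamma^{1/3})p+\Lambda^n .
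\end{equation}

\smallskip
\noindent\underline{Step 3: a return pays almost no penalty.}
By Lemma \ref{lem:static}(ii), closing $Z|_{[s,t]}$ gives a loop $x$ of period $S$ with $A_{F+V}(x)\le aS/p+C\|\zeta\|^2$. The integral of $V$ along $x$ is at least $P-C\gamma\|\zeta\|$. By \eqref{eq:short}, the lower bound \eqref{eq:plateau} applies to $x$. The terms $aS/p$ cancel, and we are left with
\begin{equation}\label{eq:Psmall}
P\le\Lambda^{-n}\gamma^2+C\gamma\|\zeta\|+C\|\zeta\|^2\lesssim\theta\gamma^2 .
\end{equation}

\smallskip
\noindent\underline{Step 4: conclusion.}
By \eqref{eq:cross} and \eqref{eq:short}, we have $\|Z_r-\Gamma_{\varphi_r}\|\lesssim\gamma$ for all $r\in[s,t]$ with $\sfd(m_r)\le\gamma$. The vector $m_r-\mu_{\varphi_r}$ is orthogonal to $\dot\mu_{\varphi_r}$, so for almost every such $r$
\[
\Big|\frac{\mathrm d}{\mathrm dr}\sfd(m_r)\Big|\le\|\dot m_r-\dot\mu_{\varphi_r}\|_\cH\lesssim\gamma .
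\]
Thus the function $\min(\sfd(m_r)/\gamma,1)$ has Lipschitz constant $\lesssim1$ on $[s,t]$. Let $h$ be its maximum. It is at least $h/2$ during a time $\gtrsim h$, so $\gamma^2h^3\lesssim P$. By \eqref{eq:Psmall}, $h\lesssim\theta^{1/3}$.

The exponents hidden in $\lesssim$ do not depend on $n$, $n_1$ or $n_2$, so this last bound defines $j_1$. Since $n_2>3j_1$ we have $h<1$, and (ii) follows.
\end{proof}

\begin{prop}[Confinement]\label{prop:confine}
Far enough along the sequence, for every $Z\in\cN(F+V)$, all times are $\frac12$-close.
\end{prop}

\begin{proof}
Choose $\theta_2=\Lambda^{-n_2}$ and $\theta_1=\Lambda^{-n_1}$ with $n_2=3j_1+3$ and $n_1=3j_1+3n_2$. Then
\[
\Lambda^{j_1}\theta_2^{1/3}\le\tfrac12,\qquad\Lambda^{j_1}\theta_1^{1/3}=\theta_2 .
\]
Call \emph{full turn} an interval of $\theta_2$-close times on which the phase takes every value in $\R/p\mathbb Z$.

Every $\theta_1$-return contains a full turn. To see this, take a shortest $\theta_1$-return inside it. One exists because closeness is a closed condition and returns have length at least $2\tau$. Lemma \ref{lem:return}(ii), with $\theta=\theta_1$, shows that all its times are $\theta_2$-close. On this interval the phase has positive derivative and comes back to its initial value, so it takes every value.

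Suppose now that some time $t_0$ is not $\frac12$-close. By Lemma \ref{lem:return}(i) there are $\theta_1$-returns, and hence full turns, on both sides of $t_0$. So $t_0$ lies in the interior of a $\theta_2$-return. Let $[s,t]$ be a shortest one with this property.

We claim that $(s,t)$ contains no $\theta_1$-return. Otherwise it contains a full turn, which cannot contain $t_0$. If this turn lies in $(s,t_0)$, it contains a time $s'$ with the same phase as $t$. Then $[s',t]$ is a shorter $\theta_2$-return around $t_0$. The case of a turn in $(t_0,t)$ is symmetric.

Lemma \ref{lem:return}(ii), with $\theta=\theta_2$, now shows that $t_0$ is $\frac12$-close. This is a contradiction.
\end{proof}

\section{Turnpike estimates}\label{sec:turnpike}

Let $F$ be a polynomial with $\lambda(F)=0$, and fix a small $\eps>0$. We treat two cases together.

\smallskip
\noindent\emph{Case P: no steady state is optimal.} We use the sequence $(\Gamma,\gamma,V)$ of Section \ref{sec:confine}. We call an extremal \emph{tubular} on an interval if, at all times of this interval,
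\[
\sfd(m_t)<\gamma\qquad\text{and}\qquad\|Z_t-\Gamma_{\varphi(m_t)}\|<2\sqrt\gamma .
\]
Its phase, lifted to $\R$, has derivative $1+O(\sqrt\gamma)$. We can therefore use the phase as a parameter, and we write $Z[\varphi]$ for the value of $Z$ at phase $\varphi$. By \eqref{eq:phase} and the Fokker--Planck equation, $\dot\varphi$ is a function of $\varphi$ and $Z[\varphi]$. This function is $p$-periodic in the first variable and uniformly Lipschitz in the second.

\smallskip
\noindent\emph{Case S: some steady state is optimal.} By Lemma \ref{lem:reg}(i), it is a stationary extremal $\bar Z=(\bar m,\bar u)$. Like every optimal loop it belongs to $\cN(F)$, because a shortcut would produce a loop with $\hA_F<0$. We take $V(m)=\frac\eps2\|m-\bar m\|_\cH^2$ and any sequence $\gamma\to0$. An extremal is \emph{tubular} if $\|Z_t-\bar Z\|<\gamma$, and its phase is the time.

\begin{lemma}\label{lem:tubular}
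In both cases, far enough along the sequence, every element of $\cN(F+V)$ is tubular on $\R$.
\end{lemma}

\begin{proof}
In Case P this is Proposition \ref{prop:confine}. In Case S we have $\lambda(F+V)=0$. Let $Z\in\cN(F+V)$. Then $A_{F+V}(Z;I)\le C$ and $A_F(Z;I)\ge-C$ for all $I$, so $\int_\R V(m_t)\De t<\infty$. Hence $\|m_t-\bar m\|\to0$ along sequences $s_i\to-\infty$ and $t_i\to\infty$.

By Lemma \ref{lem:static}(ii), closing $Z|_{[s_i,t_i]}$ gives loops with $A_{F+V}\to0$. Since $A_F\ge0$ on loops, we get $\int_\R V(m_t)\De t=0$. So $m\equiv\bar m$, and the Fokker--Planck equation gives $u\equiv\bar u$.
\end{proof}

\subsection{The linearized system}

Let $Y=(m,u)$ be an element of $\cN(F)$ in Case P, and let $Y=\bar Z$ in Case S. Let $\Pi_t$ be the orthogonal projection of $\cH$ onto the orthogonal complement of $\dot m_t$. In Case S it is the identity. For $z=(\rho,v)$ with zero spatial means, consider
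\begin{equation}\label{eq:lin}
\begin{cases}
\dot v+\Delta v+(b-\nabla u)\cdot\nabla v+\delta^2F(m)\rho+\eps J\Pi\rho=0\quad\text{up to a function of time},\\
\dot\rho-\Delta\rho+\dv((b-\nabla u)\rho)=\dv(m\nabla v),\\
\ip v{\dot m}=\ip{\dot u}\rho .
\end{cases}
\end{equation}
The last condition says that the energy does not vary. Note that $\dot Y$ is a solution. By interior parabolic estimates, applied first to $v$ and then to $\rho$, solutions which are locally bounded in $\|\cdot\|$ are locally precompact in this norm.

\begin{lemma}\label{lem:liouville}
Let $z$ solve \eqref{eq:lin} on $\R$. Suppose that $\|z_t-\vartheta_t\dot Y_t\|$ is bounded for some Lipschitz function $\vartheta:\R\to\R$. Then $z$ is a constant multiple of $\dot Y$.
\end{lemma}

\begin{proof}
\noindent\underline{Step 1: the case $\Pi\rho\equiv0$.}
Write $\rho_t=\varsigma_t\dot m_t$, with $\varsigma=0$ in Case S. The second equation of \eqref{eq:lin}, used for $z$ and for $\dot Y$, gives
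\[
\dot\varsigma\,\dot m=\dv\big(m\nabla(v-\varsigma\dot u)\big).
\]
Test this against $v-\varsigma\dot u$. The left side vanishes by the third equation. So $v=\varsigma\dot u$, and $\varsigma$ is constant.

\smallskip
\noindent\underline{Step 2: second variation with free duration.}
Let $N(t)=\min_{\varsigma\in\R}\|z_t-\varsigma\dot Y_t\|$, and let the minimum be attained at $\varsigma_t$. We claim that, for $s<t$,
\begin{equation}\label{eq:cacc}
\eps\int_s^t\|\Pi\rho\|^2_\cH\De r\le C\big(N(s)^2+N(t)^2\big).
\end{equation}
Put $Q=\int_s^t\big(\int|\nabla v|^2\De m+\ip{\delta^2F(m)\rho}\rho\big)\De r$. Differentiating $\ip v\rho$ gives
\begin{equation}\label{eq:duality}
Q+\eps\int_s^t\|\Pi\rho\|_\cH^2\De r=-\big[\ip v\rho\big]_s^t .
\end{equation}
For small $h$, the pair $x^h=\big(m+h\rho,\,-\nabla u-hm\nabla v/(m+h\rho)\big)$ is a path on $[s,t]$. By \eqref{eq:expand},
\[
A_F(x^h)=A_F(Y;[s,t])-h\big[\ip u\rho\big]_s^t+\tfrac12h^2Q+o(h^2).
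\]

For $r\in\{s,t\}$, let $r'=r+h\varsigma_r$ and $\zeta_r=m_r+h\rho_r-m_{r'}$. Then $\|\zeta_r\|\le|h|N(r)+o(h)$. Move the final point of $Y|_{[s'-1,s']}$ by $\zeta_s$ and the initial point of $Y|_{[t',t'+1]}$ by $\zeta_t$, and put $x^h$ between the two. Since $Y$ is semi-static for $F$,
\[
A_F(x^h)\ge A_F(Y;[s',t'])-\big[\ip{u_{r'}}{\zeta_r}\big]_{r=s}^{r=t}-C\|\zeta_s\|^2-C\|\zeta_t\|^2 .
\]

The energy of $Y$ is zero, so its running cost equals $-\ip u{\dot m}$. The last two displays therefore give
\[
\tfrac12h^2Q\ge B_t-B_s-Ch^2\big(N(s)^2+N(t)^2\big)+o(h^2),
\]
where
\[
B_r=\int_r^{r'}\ip{u_{r'}-u_q}{\dot m_q}\De q-h\ip{u_{r'}-u_r}{\rho_r}
=h^2\Big(\tfrac12\varsigma_r^2\ip{\dot u_r}{\dot m_r}-\varsigma_r\ip{\dot u_r}{\rho_r}\Big)+o(h^2).
\]
Divide by $h^2/2$, let $h\to0$ and use \eqref{eq:duality}. We obtain
\[
\eps\int_s^t\|\Pi\rho\|_\cH^2\De r\le-\Big[\ip v\rho-2\varsigma\ip{\dot u}\rho+\varsigma^2\ip{\dot u}{\dot m}\Big]_s^t+C\big(N(s)^2+N(t)^2\big).
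\]
By the third equation of \eqref{eq:lin}, the expression in brackets equals $\ip{v-\varsigma\dot u}{\rho-\varsigma\dot m}$. Its absolute value is at most $N^2$, which proves \eqref{eq:cacc}.

\smallskip
\noindent\underline{Step 3: conclusion.}
Since $N$ is bounded, \eqref{eq:cacc} shows that $\|\Pi\rho\|_\cH^2$ is integrable on $\R$. Let $|t_i|\to\infty$. The solutions $(z-\vartheta_{t_i}\dot Y)_{t_i+\cdot}$ are locally bounded, uniformly in $i$, because $\vartheta$ is Lipschitz. A subsequence converges to a solution of \eqref{eq:lin} along a limit of translates of $Y$. This solution has $\Pi\rho\equiv0$, so Step 1 applies to it. It follows that $N(t_i)\to0$.

Letting $s\to-\infty$ and $t\to\infty$ in \eqref{eq:cacc}, we get $\Pi\rho\equiv0$. Step 1 concludes the proof.
\end{proof}

\subsection{Contraction in the tube}

\begin{prop}\label{prop:contract}
There is $\ell\ge1$ with the following property. Let $\gamma\le1/\ell$ and $\|W\|_\cC\le1/\ell$. Let $Z$ and $Z'$ be extremals of $F+V+W$ which are tubular for phases in $[\varphi_0-\ell,\varphi_0+\ell]$, and let $E$ and $E'$ be their energies. Then $D(\varphi)=\|Z[\varphi]-Z'[\varphi]\|$ satisfies
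\begin{equation}\label{eq:three}
D(\varphi_0)\le\frac12\sup_{|\varphi-\varphi_0|\le\ell}D(\varphi)+\ell\,|E-E'| .
\end{equation}
In Case S the last term can be omitted.
\end{prop}

\begin{proof}
Suppose that there is a counterexample for each $\ell\in\mathbb N$. Then $D_0=D(\varphi_0)$ is positive and tends to $0$, and $D\le2D_0$ on the whole interval. In Case P we also have $|E-E'|=o(D_0)$.

Shift time so that both extremals have phase $\varphi_0$ at $t=0$. Along a subsequence they converge to the same extremal $Y=(m,u)$. In Case S it is $\bar Z$, and in Case P it belongs to $\cN(F)$ by \eqref{eq:limits}.

Let $t'$ be the time at which $Z'$ has the phase that $Z$ has at time $t$. Since $\dot\varphi$ depends on $Z[\varphi]$ in a Lipschitz way, the functions $\vartheta_t=(t'-t)/D_0$ are uniformly Lipschitz. They vanish at $t=0$, and
\[
\frac{Z_t-Z'_t}{D_0}=\frac{Z_t-Z'_{t'}}{D_0}+\vartheta_t\dot Z'_t+o(1)
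\]
locally uniformly in time. The first term on the right has norm at most $2$. So the left side is locally bounded.

Subtracting the two systems \eqref{eq:mfg} shows that the left side solves a linear parabolic system. By interior estimates, a further subsequence converges in $\|\cdot\|$ to some $z=(\rho,v)$, and $\vartheta$ converges as well. In the limit, $\|z_0\|=1$ and $\|z_t-\vartheta_t\dot Y_t\|\le2$.

We check that $z$ solves \eqref{eq:lin}. The contribution of $W$ disappears, since $\|W\|_\cC\to0$. In Case S the Hessian of $V$ is $\eps$ times the identity, and the third equation is trivial.

In Case P, for fixed $t$, the two densities at time $t$ lie in the tube, and their phases differ by $o(1)$. Near each of them, $V$ therefore equals $\eps/2$ times the squared distance to one and the same short arc of $\Gamma$. This last function has uniformly bounded third derivatives on a ball of fixed radius. By \eqref{eq:phase}, its Hessian on the segment joining the two densities tends to $\eps\Pi_t$. This gives the first equation of \eqref{eq:lin}. The third equation follows from $|E-E'|=o(D_0)$, from the derivative of \eqref{eq:energy}, and from the fact that the Lipschitz constant of $V+W$ tends to $0$.

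By Lemma \ref{lem:liouville}, $z$ is a multiple of $\dot Y$. In Case S this means $z=0$. In Case P the two extremals have the same phase at $t=0$, so $(\rho_0,\dot m_0)_\cH=0$, and again $z=0$. This contradicts $\|z_0\|=1$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:main} and Proposition \ref{prop:alternatives}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\cO$ be the interior of the set of interactions for which (a) and (b) hold. We must show that $\cO$ is dense. Polynomials are dense, additive constants play no role, and $\|V\|_\cC\le C\eps$ with $\eps$ arbitrarily small. It therefore suffices to prove that $F+V\in\cO$ for one term of the sequence.

Fix a term to which Lemma \ref{lem:tubular} and Proposition \ref{prop:contract} apply, and let $F'=F+V+W$. Being tubular at a given time is an open condition on $Z_t$. By compactness and Lemma \ref{lem:static}(iii), all elements of $\cN(F')$ are tubular on $\R$ when $\|W\|_\cC$ is small enough. We fix such a $W$, with $\|W\|_\cC\le1/\ell$.

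\smallskip
\noindent\underline{Step 1: proof of (a).}
Any two elements of $\cN(F')$ have the same energy $\lambda(F')$, and their distance $D$ is bounded. Taking the supremum over $\varphi_0$ in \eqref{eq:three} gives $D\equiv0$. So $\cN(F')$ consists of the translates of one extremal $Z^\infty$.

In Case S, comparing $Z^\infty$ with its time translates shows that it is stationary. In Case P, comparing two lifts of its phase gives $Z^\infty[\varphi+p]=Z^\infty[\varphi]$. So $Z^\infty$ is periodic in time, with some period $p^\infty$, and it is not stationary.

By Lemma \ref{lem:static}(i), $\hA_{F'}$ vanishes on a period of $Z^\infty$, so $Z^\infty$ is an optimal loop. Conversely, every optimal loop belongs to $\cN(F')$.

\smallskip
\noindent\underline{Step 2: exponential attraction.}
Fix $G$. By Lemma \ref{lem:static}(iv) there is $T_0$, independent of $T$ and $m_0$, such that every optimal solution $Z$ of \eqref{eq:control} for $F'$ is tubular on $[T_0,T-T_0]$. Let $\bar E=E-\lambda(F')$.

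Iterate \eqref{eq:three} for $Z$ and $Z^\infty$. The phase has speed at least $\frac12$, so with $\omega=\log2/(2\ell)$ the distance at the phase of $Z_t$ satisfies
\begin{equation}\label{eq:almost}
D\le C\big(e^{-\omega t}+e^{-\omega(T-t)}\big)+2\ell|\bar E|,\qquad t\in[T_0,T-T_0].
\end{equation}
The last term is absent in Case S. For the other times in $[1,T-1]$, and for bounded $T$, the estimates in (b) follow from Lemma \ref{lem:reg}(ii). This proves \eqref{eq:tpS}.

\smallskip
\noindent\underline{Step 3: the energy in Case P.}
It remains to show that $|\bar E|\le C/T$ for large $T$. Let $t_0=T/2$, and let $t_1$ be the time at which the phase has advanced by $p$ from its value at $t_0$. By Lemma \ref{lem:static}(iv) and \eqref{eq:almost}, $D^2\le C/T$ at both times.

Use Lemma \ref{lem:move}(i) on both sides of $t_0$ to move $m_{t_0}$ onto $Z^\infty$. The linear terms cancel, so this costs at most $C/T$. Insert one period of $Z^\infty$ at that point. Restore the horizon by shortening $Z|_{[1,T/4]}$ by $p^\infty$, using Lemma \ref{lem:move}(ii). Since $Z$ is optimal,
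\[
0\le-\bar E\,p^\infty+C/T .
\]

In the same way, move $m_{t_1}$ to $m_{t_0}$ and delete the resulting loop, on which $\hA_{F'}\ge0$. Restore the horizon by lengthening $Z|_{[1,T/4]}$. This gives
\[
0\le\bar E\,(t_1-t_0)+C/T .
\]
Since $t_1-t_0\ge p/2$, we get $|\bar E|\le C/T$. Now \eqref{eq:tpP} follows from \eqref{eq:almost}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:alternatives}]
(i) Let $b=\nabla B$, and let $(m,\alpha)$ be an optimal loop. It is smooth and positive by Lemma \ref{lem:reg}. Put $q=b+\alpha-\nabla\log m$, so that $\dot m+\dv(qm)=0$ and $\alpha=q+\nabla(\log m-B)$.

In the expansion of $\frac12\int|\alpha|^2\De m$, the cross term is the time derivative of $\int(\log m-B)\De m$. It integrates to zero over a period. The action is therefore the time integral of
\[
\frac12\int|q|^2\De m+\Big(\frac12\int|\nabla(\log m-B)|^2\De m+F(m)\Big).
\]
The expression in parentheses is the cost of the steady state $(m_t,\nabla\log m_t-b)$, so it is at least $\lambda(F)$. Hence $q=0$, and the loop is stationary.

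(ii) Suppose that a steady state $(m,\alpha)$ is optimal for $F_\kappa$. The flux $\Phi=(1+\alpha)m-m'$ is constant, and the cost of the steady state is
\[
S(m)+\frac12\int(\Phi/m-1)^2m,\qquad\text{where}\quad S(m)=\int\frac{|m'|^2}{2m}+F_\kappa(m).
\]
Now $S(m)$ is the mean action of the travelling wave $m(x-t)$ with control $m'/m$. Optimality therefore forces $m\equiv1$ and $\lambda(F_\kappa)=0$. For large $\kappa$ this is impossible, because $S(1+\frac12\cos2\pi x)<0$.

By Lemma \ref{lem:reg} and the continuity of $\lambda$, the interactions which have an optimal steady state form a closed set. So no $F$ near $F_\kappa$ has one.
\end{proof}

\section{Tonelli Lagrangians}\label{sec:tonelli}

\begin{proof}[Proof of Theorem \ref{thm:mane}]
We translate the objects of the previous sections, and then go through each place where the mean field structure was used.

\smallskip
\noindent\underline{The objects.}
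Take $\cC=C^2(M)$, and let smooth functions play the role of polynomials. A path is an absolutely continuous curve $m$ in $M$, with action $A_F=\int(L(m,\dot m)+F(m))\De t$. A steady state is a constant curve. An extremal is a solution of the Euler--Lagrange equation, written $Z=(m,u)$ with $u=-\partial_vL(m,\dot m)$. Its energy $E=L+F+\ip u{\dot m}$ is conserved. The derivative of $E$ in a direction $(\rho,v)$ is again $\ip v{\dot m}-\ip{\dot u}\rho$.

Then $-\lambda(F)$ is Ma\~n\'e's critical value, and $\cN(F)$ is the set of orbits in the Ma\~n\'e set. We embed $M$ in a Euclidean space $\cH$. We embed $T^*M$ in a Euclidean space as well, and write $\|\cdot\|$ for its norm. Expressions such as $m+\zeta$ and $\ip u\zeta$ involve only nearby points, and are read in a chart of a fixed finite atlas. The functions $\sfd$, $\varphi$ and $V$ are defined on $\cH$ as before, and then restricted to $M$.

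\smallskip
\noindent\underline{Section \ref{sec:extremals}.}
By Tonelli's theorem, minimizers exist and are extremals. The speeds of minimizing loops, and of minimizing curves of duration at least $1$, are bounded uniformly for $F$ in bounded sets \cite{CIbook}. We consider only extremals obeying such a bound. Then $Z$, $\dot Z$ and $\ddot Z$ are bounded, which replaces Lemma \ref{lem:reg}.

Lemma \ref{lem:move}(i) is the first variation formula with a quadratic remainder, for a variation supported in a chart around the endpoint. Lemma \ref{lem:move}(ii) and Lemma \ref{lem:static} were deduced from these facts and from the possibility of joining two states in unit time with bounded action. Here geodesics provide such a connection, and one may take $G=0$.

\smallskip
\noindent\underline{Section \ref{sec:confine}.}
In finite dimension \eqref{eq:interp} is trivial, so Lemma \ref{lem:analytic} is not needed. The rest of the section uses only Section \ref{sec:extremals} and two further facts. The first is that the time derivatives of $\Gamma$ are bounded, which holds because $L+F$ is smooth. The second is that $\dot m$ is a Lipschitz function of $Z$, which holds by the Legendre transform. Hence Proposition \ref{prop:confine} holds.

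\smallskip
\noindent\underline{Section \ref{sec:turnpike}.}
In Lemma \ref{lem:tubular}, the equality $u\equiv\bar u$ now follows from $u=-\partial_vL(\bar m,0)$.

For Lemma \ref{lem:liouville} and Proposition \ref{prop:contract}, use a chart around $\bar m$ in Case S. In Case P use Fermi coordinates along the immersed curve $m:\R\to M$. These coordinates have uniform bounds, because the speed of the curve is bounded below and its derivatives are bounded.

The first two equations of \eqref{eq:lin} become the Jacobi equation of $L+F$, with the form $\eps\|\Pi\rho\|_\cH^2$ added to the Hessian of $F$, and with $v=-\partial_{vm}L\,\rho-\partial_{vv}L\,\dot\rho$. This is a linear ordinary differential equation, so no parabolic estimate is needed.

In Step 1 of Lemma \ref{lem:liouville}, the relation $\rho=\varsigma\dot m$ gives $v-\varsigma\dot u=-\dot\varsigma\,\partial_{vv}L\,\dot m$. The third equation of \eqref{eq:lin} then yields $\dot\varsigma\,\ip{\partial_{vv}L\,\dot m}{\dot m}=0$, so $\varsigma$ is constant and $v=\varsigma\dot u$.

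In Step 2, let $x^h=m+h\rho$, and let $Q$ be the second variation of $A_F$ in the direction $\rho$. Then \eqref{eq:duality} is the usual integration by parts for Jacobi fields, and the expansion of $A_F(x^h)$ is Taylor's formula. The remaining computations, and the proof of Proposition \ref{prop:contract}, are unchanged.

\smallskip
\noindent\underline{Conclusion.}
The beginning and Step 1 of the proof of Theorem \ref{thm:main} now apply. Arbitrarily near any given potential, they give a ball in $C^2(M)$ on which the Ma\~n\'e set is a single tubular fixed point or periodic orbit $Z^\infty$.

It remains to prove hyperbolicity. Extremals starting close enough to $Z^\infty$ stay tubular over any given bounded range of phases. In Case P, restrict to those with the same energy as $Z^\infty$. Apply \eqref{eq:three} to them, and differentiate with respect to the initial condition. We find that every solution $z$ of the linearized flow, parametrized by the phase, satisfies
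\[
\|z[\varphi_0]\|\le\tfrac12\sup_{|\varphi-\varphi_0|\le\ell}\|z[\varphi]\|\qquad\text{for all }\varphi_0 .
\]
So there is no nonzero bounded solution. In Case P this means that the linearized Poincar\'e map on the energy level has no eigenvalue of modulus one. In Case S it means that the linearized vector field has no purely imaginary eigenvalue.
\end{proof}

\end{document}
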